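\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[colorlinks,linkcolor=purple,citecolor=blue]{hyperref}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}

\newcommand{\F}{\mathbb{F}}
\newcommand{\E}{\mathop{\mathbb{E}}}
\newcommand{\TV}{d_{\mathrm{TV}}}
\newcommand{\adv}{\mathrm{adv}}
\newcommand{\avg}{\mathop{\mathrm{avg}}}
\newcommand{\nxt}{\mathrm{next}}
\newcommand{\Sim}{\textbf{Simulator}}

\title{Learning Parities with Two-Way Read--Write Access to the Samples}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We show that a learner that moves freely along a tape of $n$-bit parity samples, overwrites the tape as it likes, and visits each cell at most $k\le n^{1/5}$ times needs either $\Omega(n^2/k^5)$ bits of memory or $2^{\Omega(n/k^4)}$ samples. The same holds for distinguishing the samples from uniform bits. For constant $k$ this gives the optimal bound of $\Omega(n^2)$ memory or $2^{\Omega(n)}$ samples, which was previously known for read-only passes made in one fixed order. The proof adapts the checkpoint simulation of Cheng, Huang, and Wu from random tapes to samples from an unknown distribution.
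\end{abstract}

\section{Introduction}

Memory--sample lower bounds show that some learning problems cannot be solved efficiently without a large memory. Their proofs depend heavily on how the learner accesses its samples. We review what is known for the central example, parity learning, in which the learner receives random linear equations over $\F_2$ in an unknown $x\in\F_2^n$.

The study of learning under memory constraints was started by Shamir~\cite{Sha14} and by Steinhardt, Valiant, and Wager~\cite{SVW16}. The latter proved that parity learning needs exponentially many samples if only a small constant fraction of $n$ bits is communicated about each sample, and conjectured a quadratic memory bound. Raz~\cite{Raz16} proved the conjecture: a learner that sees each sample once needs $\Omega(n^2)$ bits of memory or $2^{\Omega(n)}$ samples. His theorem was extended to sparse parities~\cite{KRT17}, to large classes of learning problems~\cite{Raz17,MM18,BOY18,GRT18}, and to distinguishing problems~\cite{GKR20}, always for one pass. For several passes, Dagan and Shamir~\cite{DS18} obtained polynomial sample lower bounds for detecting correlations. Garg, Raz, and Tal~\cite{GRT19} showed that two-pass parity learning needs $\Omega(n^{1.5})$ memory or $2^{\Omega(\sqrt n)}$ samples. Lyu, Tal, Wu, and Yang~\cite{LTWY23} showed that $q$ passes need $n^2/c_q$ memory or $2^{n/c_q}$ samples, where $c_q=O(100^{3^q})$. More recently, information complexity has given multi-pass bounds for other learning and detection problems~\cite{LWZ25,GHPS26}.

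In these multi-pass results, every pass reads the samples in the same order and leaves them unchanged. As far as we know, no bound with superlinear memory and superpolynomially many samples was known even for one forward pass followed by one backward pass. This leaves a basic question: does parity learning remain hard when the learner can go back to its samples at times and places of its own choosing?

We answer this question for a head that visits each cell a bounded number of times. With a read-only tape, this is the access model of Impagliazzo, Nisan, and Wigderson~\cite{INW94}, recently studied for random tapes in~\cite{CW26,CHW26}. We also allow writing, as in Hennie's machines~\cite{Hen65}.

\begin{definition}[$k$-Visit Learner]\label{def:learner}
A \emph{$k$-visit learner} with memory $S$ and $T$ samples has at most $2^S$ states and a tape of $T$ cells.
\begin{itemize}
\item \textbf{Two-way read--write access.} Cell $i$ initially holds the $i$-th sample and has unlimited capacity. The head starts on cell $1$ in a fixed state. In one \emph{visit}, the learner rewrites the current cell, changes its state, and either moves to an adjacent cell or halts. These actions are arbitrary functions of the position, the state, and the contents of the cell. The output is a function of the final state.
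\item \textbf{Bounded visits.} On every input, each cell is visited at most $k$ times.
\end{itemize}
A randomized learner is a distribution over such learners.
\end{definition}

\begin{definition}[Parity Samples]
A \emph{parity tape} holds $(a_i,\langle a_i,x\rangle)$ in cell $i$, where $x,a_1,\ldots,a_T\in\F_2^n$ are independent and uniform. A \emph{uniform tape} holds independent uniform elements of $\F_2^{n+1}$.
\end{definition}

\subsection{Our Results}

\begin{theorem}[Two-Way Lower Bound]\label{thm:main}
There is an absolute constant $c>0$ such that the following holds for all sufficiently large $n$ and all $1\le k\le n^{1/5}$. Consider a randomized $k$-visit learner with
\[
S\le \frac{c\,n^2}{k^5}\qquad\text{and}\qquad T\le 2^{cn/k^4}.
\]
\begin{enumerate}
\item Its output distributions on a parity tape and on a uniform tape have total variation distance at most $2^{-cn/k^3}$.
\item On a parity tape, it outputs $x$ with probability at most $2^{-cn/k^3}$.
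\end{enumerate}
\end{theorem}

For constant $k$, a learner therefore needs $\Omega(n^2)$ memory or $2^{\Omega(n)}$ samples. Gaussian elimination and exhaustive search show that both bounds are optimal.

The memory bound must decay polynomially in $k$. Take $T=2n$ and $1\le b\le n$. A learner can collect $b$ new pivot rows in a rightward sweep. In a leftward sweep it clears their pivot columns from the other cells and writes the reduced rows back. This performs Gauss--Jordan elimination with $S=O(bn)$ and $k=O(n/b)$. So the optimal exponent of $k$ lies between $1$ and $5$; we do not determine it.

Raz~\cite{Raz16} used his theorem to encrypt against an adversary that cannot store the ciphertext. Our theorem shows that the same scheme withstands an adversary that records the whole ciphertext on a tape.

\begin{corollary}\label{cor:encryption}
Encrypt $b\in\F_2^T$ under a uniform key $x\in\F_2^n$ as $(a_i,\langle a_i,x\rangle+b_i)_{i\le T}$, with independent uniform $a_i$. For any two messages, a $k$-visit adversary with the parameters of Theorem~\ref{thm:main} distinguishes their encryptions with advantage at most $2^{1-cn/k^3}$.
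\end{corollary}

\subsection{Other Related Access Models}

A \emph{$q$-pass learner} is a $2q$-visit learner, since the head can walk back after each pass. The same holds in the \emph{W-Stream} model~\cite{DFR06} when each item is rewritten in place. In these models the head follows a fixed route. A $k$-visit learner may reverse direction exponentially many times, at places that depend on the data.

Definition~\ref{def:learner} can also be read as a \emph{protocol on a path}, in which each player holds one sample and has unlimited local memory. Cutting the path in two gives a two-party linear algebra problem, for which quadratic communication bounds are known~\cite{SW12}. This reduction is useless once one side holds enough samples to determine $x$.

In the \emph{random-access} model, the learner jumps to any sample and reads each at most $k$ times. Our proof uses the locality of the head and does not cover this model. It also uses the linear structure of parities, so it does not cover all the problems of~\cite{GRT18}.

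\section{Technical Overview}

We use a homogeneous form of the problem. The samples are uniform in a space $Z$, which is either a known space $V$ or a random hyperplane of $V$. We show that the learner cannot tell which.

\paragraph{Checkpoints from exhausted cells.}
The key idea comes from Cheng, Huang, and Wu~\cite{CHW26}. Suppose that each cell may be crossed $r$ times. After a cell's last crossing, the head is confined to one side of it. The execution thus determines a nested sequence of live intervals, and inside each of them the past execution made at most $r-1$ crossings per cell. A \emph{checkpoint} records the live interval and the history of its boundary. Given the checkpoint, the samples inside the interval are independent of those outside. One can therefore discard the inside samples and redraw them, conditioned on the checkpoint, whenever they are needed.

In~\cite{CHW26} the redrawing is done by recursive rejection sampling, in time $2^{O(k^2(S+\log(n+T)))}$. For a random tape and logarithmic space this is affordable. Here each rejected trial would consume real samples, far more than $2^n$ in total, and a one-pass lower bound says nothing about so many samples.

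\paragraph{A stored subspace in place of rejected samples.}
Assume inductively that executions with $r-1$ crossings cannot distinguish $Z$ from a random subspace $U\subseteq Z$. Then we may pretend that the samples in the live interval come from $U$. A simulator that stores $U$ can generate such samples with its own coins, so it can condition on a checkpoint of arbitrarily small probability without reading anything. Replacing a uniform matrix by one of low rank is familiar from lossy-mode arguments in cryptography~\cite{GKPV10}.

\paragraph{Refreshing the subspace.}
We cannot keep one $U$ throughout, because that would assume the statement for $r$ crossings. A cell that leaves the live interval must become uniform in $Z$ and independent of $U$. We shrink the interval one cell at a time and refresh $U$ at each step. The simulator first reads $\lambda$ real samples and adds them to $U$, obtaining $U^+$. It then advances the checkpoint using samples from $U^+$. Finally it picks a new $U\subset U^+$, with probability proportional to the likelihood of the new checkpoint. Given the new $U$, the sample in the departed cell is $2^{-\lambda}$-close to uniform in $Z$. The simulator makes one pass and reads about $T\lambda$ samples.

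\paragraph{Keeping the loss additive.}
Applying a one-pass lower bound to this simulator directly would lose a constant factor in the dimension for each unit of $r$. To avoid this, we give the simulator a subspace $U_0\subseteq Z$ of codimension $K\approx n/k$ in $V$ for free, and it stores only $U/U_0$. The induction must now tolerate a test that learns $U_0$. The learner itself never sees $U_0$, so it is enough to allow a \emph{late hint}: a subspace of $Z$ of small codimension $\Delta$, revealed after the execution ends.

\paragraph{Memory and samples.}
The simulator works in a space of dimension $K$ and stores about $\Delta$ vectors and one checkpoint. We prove a one-pass bound with a sharp leading constant, following Raz's original argument~\cite{Raz16}: memory $M$ tolerates hints of codimension about $M/K$, plus $O(\lambda)$. Each unit of $r$ then costs $K$ dimensions, raises $\Delta$ by an additive $\Theta(n/k^3)$, and multiplies the error by $O(nT^2)$. There are $2k+1$ such steps.

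\section{One-Pass Simulation}

\paragraph{Some basic definitions.}
All vector spaces are over $\F_2$, and logarithms have base $2$. For a space $A$, \emph{$A$-samples} are independent uniform elements of $A$. Random subspaces and random chains of subspaces are uniform among those with the stated dimensions. For $W\subseteq V$, we write $W^\perp$ for the space of linear functionals on $V$ that vanish on $W$. We write $\TV$ for total variation distance, which is half the $\ell_1$ distance.

A \emph{one-pass program} of length $N$ and memory $M$ has layers $0,\ldots,N$, each with at most $2^M$ states. It moves from layer $t-1$ to layer $t$ by an arbitrary, possibly randomized, function of its state and the $t$-th sample.

\paragraph{Organization of this section.}
Section~\ref{sec:capped} defines capped executions and their checkpoints. Section~\ref{sec:algorithm} describes the simulator, and Section~\ref{sec:correctness} bounds its error. Section~\ref{sec:onepass} proves the one-pass bound. Section~\ref{sec:induction} combines these results and proves the main theorem.

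\subsection{Capped Executions and Checkpoints}\label{sec:capped}

It is convenient to keep the head between cells, so that the direction of each crossing is known before it happens. For $0\le p\le T$, \emph{cut $p$} lies between cells $p$ and $p+1$. Fix a set $Q$ of $2^{S+3}$ states, half with direction left and half with direction right. A \emph{configuration} is a cut together with a state. It \emph{faces} the adjacent cell in the direction of its state.

\begin{definition}[Line System]
A \emph{line system} on a nonempty interval $J\subseteq[1,T]$ has the following parts.
\begin{itemize}
\item Each cell $i\in J$ has a response function $f_i(z;q_1,\ldots,q_t)\in Q$. Its arguments are a sample and a sequence of states.
\item An \emph{entry} is a configuration at a boundary cut of $J$ that faces into $J$, and an \emph{exit} is one that faces out. The \emph{environment} maps each list of previous entries and exits either to an entry or to ``stop''. An entry that follows an exit must be at the same cut as that exit.
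\end{itemize}
\end{definition}

\begin{definition}[Capped Execution]
Given samples $(z_i)_{i\in J}$ and $r\ge0$, the \emph{$r$-capped execution} first asks the environment for an entry. It then repeats the following rules.
\begin{itemize}
\item If the head faces a cell $i\in J$ that has been crossed $r$ times, the execution ends in an \emph{overflow}.
\item If the head faces any other cell $i\in J$, it crosses $i$ and takes the state $f_i(z_i;q_1,\ldots,q_t)$. Here $q_1,\ldots,q_t$ are the states in which the crossings of $i$ began, including the current one.
\item If the head is at an exit, the environment supplies the next entry.
\end{itemize}
The execution also ends when the environment says ``stop''. Its \emph{history} is the list of supplied entries and exits. Its \emph{report} is the history, followed by the overflow configuration if there is one. We write $\rho_r(A)$ for the report on $A$-samples.
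\end{definition}

Every entry except possibly the last is followed by a crossing of an end cell of $J$. Hence there are at most $2r+1$ entries, and a report lists at most $4r+3$ configurations.

\begin{lemma}\label{lem:initial}
For every deterministic $k$-visit learner there is a line system on $[1,T]$ whose $(2k+1)$-capped report determines the learner's output.
\end{lemma}

\begin{proof}
A state consists of a learner state, a direction, and one of the modes \emph{work}, \emph{return}, and \emph{finish}. The environment enters at cut $0$ with the initial learner state in mode work, and it stops at the first exit.

Crossing a cell in mode work performs one visit to it. If the learner then moves on in the direction of the crossing, the direction and mode stay the same. If it turns back, the direction is reversed and the mode becomes return. A crossing in mode return only resets the mode to work. If the learner halts, the direction becomes left and the mode becomes finish. Crossings in mode finish change nothing.

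The contents of a cell are determined by its sample and the states in which its crossings began, so these rules define response functions. Each visit uses at most two crossings, and the final walk uses at most one more per cell. Thus no overflow occurs, and the exit contains the learner's final state.
\end{proof}

We will bound the following quantity by induction on $r$.

\begin{definition}[Advantage with a Late Hint]
Let $\dim V=m$ and $1\le\Delta\le m$. Let $R\subseteq V$ be a random subspace of codimension $\Delta$, and let $Z$ be a random hyperplane of $V$ containing $R$. Define
\[
\adv_r(m,\Delta)=\sup\ \TV\bigl((\rho_r(Z),R),\ (\rho_r(V),R)\bigr),
\]
where the supremum is over all line systems with samples in $V$.
\end{definition}

Replacing $R$ by a random subspace of $R$ shows that $\adv_r(m,\Delta)$ is nonincreasing in $\Delta$. A $0$-capped execution reads no sample, so $\adv_0(m,\Delta)=0$.

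Now fix $r\ge1$ and a line system on $J$, and consider its $r$-capped execution. For an interval $I\subseteq J$, let $\tau(I)$ be the first moment at which the head faces a cell of $I$ that has been crossed $r-1$ times. If there is no such moment, let $\tau(I)$ be the end of the execution. Shrinking $I$ cannot make $\tau(I)$ earlier.

Fix an assignment $\xi$ of samples to $J\setminus I$, where $I\ne\varnothing$. The \emph{induced system} on $I$ keeps the response functions of the cells of $I$. Its environment simulates the $r$-capped execution outside $I$, using $\xi$ and the original environment. When the head next faces a cell of $I$, it supplies that configuration as an entry. If the execution ends first, it says ``stop''. The head must come back to $I$ on the side where it left, so this is a line system. Its $(r-1)$-capped execution follows the original execution up to $\tau(I)$. Let $\rho^I$ be its report. For $I=\varnothing$, let $\rho^I$ be empty.

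\begin{definition}[Checkpoints]
Define intervals $J=I_0\supset I_1\supset\cdots\supset I_{|J|}=\varnothing$ as follows. If $\rho^{I_j}$ ends in an overflow configuration with direction left, obtain $I_{j+1}$ by deleting the rightmost cell of $I_j$. Otherwise delete the leftmost cell. The $j$-th \emph{checkpoint} is
\[
D_j=(I_j,\ \rho^{I_j},\ h_j).
\]
Here $h_j$ is the report of the original execution if $\tau(I_j)$ is its end, and otherwise its history up to $\tau(I_j)$.
\end{definition}

In particular, the last checkpoint contains the report of the original execution. A checkpoint consists of two endpoints and at most $8r+6$ configurations. The number of possible checkpoints is therefore at most $2^{\sigma_r-1}$, where
\begin{equation}\label{eq:sigma}
\sigma_r=1+(8r+8)\log\bigl((T+1)2^{S+3}+1\bigr).
\end{equation}

The next two lemmas are versions of the confinement and factorization properties in~\cite{CHW26}, adapted to deleting one cell at a time.

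\begin{lemma}[Confinement]\label{lem:confinement}
From the moment $\tau(I_j)$ on, no cell outside $I_j$ is crossed.
\end{lemma}

\begin{proof}
This is trivial for $j=0$. Assume it for $j$, and let $i$ be the cell deleted from $I_j$. We must show that $i$ is not crossed from $\tau(I_{j+1})$ on. This is clear if $\tau(I_j)$ is the end of the execution.

Otherwise, at $\tau(I_j)$ the head begins the $r$-th crossing of some $v\in I_j$. By symmetry, suppose that it moves right, so that $i\le v$. The head cannot cross $v$ again, and the environment cannot move it to the other end of $J$. Hence no cell to the left of $v$ is crossed from $\tau(I_j)$ on. This settles the case $i<v$. If $i=v$, then the head does not face a cell of $I_{j+1}$ at $\tau(I_j)$. So $\tau(I_{j+1})$ comes after the last crossing of $v$.
\end{proof}

\begin{lemma}[Checkpoint Properties]\label{lem:checkpoints}
Let $I\subseteq J$ be an interval and let $j=|J|-|I|$.
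\begin{enumerate}
\item For a fixed assignment $\xi$ to $J\setminus I$, the report $\rho^I$ determines whether $I_j=I$. If $I_j=I$, it also determines $I_0,\ldots,I_j$ and $D_j$.
\item For each checkpoint $D$ with interval $I$, there is a set $E_D$ of assignments to $I$ with the following property. The event $\{D_j=D\}$ has the form $F\times E_D$ for some set $F$ of assignments to $J\setminus I$. For $j\ge1$, so does each event $\{D_j=D,\ I_{j-1}=I^-\}$.
\item There is a function $\nxt$ such that $D_{j+1}=\nxt\bigl(D_j,(z_i)_{i\in I_j}\bigr)$ whenever $j<|J|$.
\end{enumerate}
\end{lemma}

\begin{proof}
For $I=\varnothing$, the assignment $\xi$ determines the whole execution and the first two statements are trivial. Assume $I\ne\varnothing$.

\emph{First statement.}
Given $\xi$ and the exits listed in $\rho^I$, we can reconstruct everything that happens outside $I$ up to $\tau(I)$. This includes the history of the original execution, and its report if it has ended. Consider any interval $I'$ with $I\subseteq I'\subseteq J$. If some reconstructed configuration faces a cell of $I'\setminus I$ that has been crossed $r-1$ times, then the first such configuration occurs at $\tau(I')$. Otherwise $\tau(I')=\tau(I)$, and $\rho^{I'}$ ends in the same overflow as $\rho^I$, or in none. In both cases we know which cell the rule would delete from $I'$. Starting from $J$, we can thus follow the rule for as long as the current interval contains $I$. This proves the statement.

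\emph{Second statement.}
Let $\rho$ be the second component of $D$. Consider the $(r-1)$-capped execution on $I$ that is given the entries listed in $\rho$, in order, and is then told to stop. Let $E_D$ be the set of assignments to $I$ on which its report is $\rho$. By induction along the history, $\rho^I=\rho$ holds exactly when two conditions hold. The assignment to $I$ must lie in $E_D$. The induced environment, when given the exits of $\rho$, must supply the entries of $\rho$ and must then stop if $\rho$ has no overflow. The second condition involves only $\xi$. By the first statement, the remaining conditions in either event also involve only $\xi$ once $\rho^I=\rho$.

\emph{Third statement.}
The entries in $\rho^{I_j}$ and the samples in $I_j$ determine all crossings of cells of $I_j$ before $\tau(I_j)$. If the execution has not ended, we can continue it from the overflow configuration of $\rho^{I_j}$. Crossings in $I_j$ use known samples and known earlier states. The answers of the environment are determined by $h_j$ and the later exits. If the head faces a cell of $J\setminus I_j$, then by Lemma~\ref{lem:confinement} it does not cross that cell, so the execution ends there in an overflow. We thus know every crossing in $I_j$ and the whole execution after $\tau(I_j)$. Together with $D_j$, this determines $D_{j+1}$.
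\end{proof}

For a subspace $A$ and a checkpoint $D$ with interval $I$, let $e_A(D)$ be the probability that $A$-samples on $I$ lie in $E_D$. For $I=\varnothing$ it equals $1$.

\subsection{The Simulation Algorithm}\label{sec:algorithm}

Fix $r\ge1$ and a line system on $J$ with samples in a space $V$ of dimension $m$. Let $K,\Delta,\lambda$ be positive integers with $\Delta+2\lambda\le K\le m$, and put
\[
d=m-K+\Delta,\qquad N=\Delta+T\lambda.
\]
The simulator is given a subspace $U_0\subseteq V$ of dimension $m-K$. It reads $Z$-samples, where $Z$ is an unknown subspace with $U_0\subseteq Z\subseteq V$ and $\dim Z\ge m-1$.

\paragraph{$\Sim_r(U_0)$.}
\begin{enumerate}
\item \emph{Initialize.} Read $\Delta$ samples, and let $U$ be the span of $U_0$ and these samples. Using private coins, draw $U$-samples for all cells of $J$. Let $D$ be the resulting checkpoint $D_0$.
\item \emph{Repeat the following stage $|J|$ times.}
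\begin{enumerate}
\item \emph{Grow.} Read $\lambda$ samples, and let $U^+$ be the span of $U$ and these samples.
\item \emph{Advance.} Let $I$ be the interval of $D$. Using private coins, draw $u$ uniformly from $E_D\cap(U^+)^I$. Set $D\gets\nxt(D,u)$.
\item \emph{Shrink.} Among the $d$-dimensional spaces $U'$ with $U_0\subseteq U'\subseteq U^+$, choose one with probability proportional to $e_{U'}(D)$. Set $U\gets U'$.
\end{enumerate}
\item \emph{Output} the third component of $D$.
\end{enumerate}
The simulator aborts if a sample already lies in the span being extended, or if one of the distributions above is undefined.

The simulator uses each sample only modulo $U_0$. Between samples it holds a checkpoint and a subspace of $V/U_0$ spanned by at most $\Delta+\lambda$ vectors. All other work takes place inside its transitions, which do not depend on $Z$. So for fixed $U_0$ it is a one-pass program on $(Z/U_0)$-samples, of length $N$ after padding, with memory
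\begin{equation}\label{eq:memory}
M=K(\Delta+\lambda)+\sigma_r.
\end{equation}

\subsection{Correctness}\label{sec:correctness}

Throughout this subsection, assume that
\begin{equation}\label{eq:hypothesis}
\adv_{r-1}(m',\Delta)\le\varepsilon\qquad\text{for all }m'>d.
\end{equation}

\begin{lemma}[Changing the Subspace]\label{lem:comparison}
Fix a space $U^+$ of dimension $d+\lambda$. Let $U_0\subseteq U\subseteq U^+$ be a random chain with $\dim U_0=m-K$ and $\dim U=d$. For every line system with samples in $U^+$,
\[
\TV\bigl((\rho_{r-1}(U),U_0),\ (\rho_{r-1}(U^+),U_0)\bigr)\le\lambda\varepsilon.
\]
\end{lemma}

\begin{proof}
Refine the chain to a random chain $U^+=A_0\supset A_1\supset\cdots\supset A_\lambda=U\supseteq U_0$, where each $A_{i+1}$ is a hyperplane of $A_i$. Fix $i<\lambda$ and condition on $A_i$. Then $U_0$ is a random subspace of $A_i$ of codimension greater than $\Delta$, and $A_{i+1}$ is a random hyperplane of $A_i$ containing $U_0$. Also $\dim A_i>d$. By \eqref{eq:hypothesis} and monotonicity in $\Delta$, the pairs $(\rho_{r-1}(A_i),U_0)$ and $(\rho_{r-1}(A_{i+1}),U_0)$ are within distance $\varepsilon$. Sum over $i$.
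\end{proof}

\begin{lemma}[Simulation]\label{lem:simulation}
Fix $Z\subseteq V$ with $\dim Z\ge m-1$, and let $U_0$ be a random subspace of $Z$ of dimension $m-K$. Run $\Sim_r(U_0)$ on $Z$-samples and let $\widetilde\rho$ be its output. Let $\rho_r(Z)$ be independent of $U_0$. Then
\[
\TV\bigl((\widetilde\rho,U_0),\ (\rho_r(Z),U_0)\bigr)\le 3T^2\lambda\varepsilon+(2T^2+N)2^{-\lambda}.
\]
\end{lemma}

\begin{proof}
Each sample lies in the span being extended with probability at most $2^{\Delta+\lambda-K}\le2^{-\lambda}$. At a cost of $N2^{-\lambda}$ in total variation, we may therefore assume that each sample is uniform among the elements of $Z$ outside that span. Below, $\Pr[U_0,U]$ and similar expressions refer to random chains $U_0\subseteq U\subseteq U^+\subseteq Z$ with dimensions $m-K$, $d$, and $d+\lambda$.

For a checkpoint $D$ with interval $I$ of size $|J|-j$, let $P_j^A(D)$ be the probability that $D_j=D$ when $J\setminus I$ holds $Z$-samples and $I$ holds $A$-samples. Define
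\[
\nu_j(U_0,U,D)=\Pr[U_0,U]\cdot P_j^U(D).
\]
This is a nonnegative measure, though its total mass need not be $1$. After initialization, the simulator's triple $(U_0,U,D)$ has law exactly $\nu_0$. The measure $\nu_{|J|}$ is a probability distribution in which $D$ is the last checkpoint of an execution on $Z$-samples, independent of $U_0$.

For fixed $Z$, each step of the simulator is a Markov kernel, so it does not increase $\ell_1$ distances between measures. We show that one stage maps $\nu_j$ to a measure within $\ell_1$ distance $6T\lambda\varepsilon+4T2^{-\lambda}$ of $\nu_{j+1}$. Summing over at most $T$ stages and halving then proves the lemma.

\emph{Grow.}
Applying this step to $\nu_j$ and forgetting $U$ gives the measure
\[
\Pr[U_0,U^+]\cdot\avg_{U}P_j^{U}(D),
\]
where the average is over the $d$-dimensional spaces between $U_0$ and $U^+$. We compare it with
\begin{equation}\label{eq:grown}
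\Pr[U_0,U^+]\cdot P_j^{U^+}(D).
\end{equation}
Fix the interval $I$ of $D$, the space $U^+$, and the samples outside $I$. By Lemma~\ref{lem:checkpoints}(1), the $(r-1)$-capped report of the induced system determines whether $I_j=I$, and if so it determines $D_j$. The induced system does not depend on $U_0$ or $U$. By Lemma~\ref{lem:comparison} and averaging, the checkpoints with interval $I$ contribute at most $2\lambda\varepsilon$ to the $\ell_1$ distance. There are at most $T$ choices of $I$, so the distance is at most $2T\lambda\varepsilon$.

\emph{Advance.}
Let $D'$ be a checkpoint whose interval $I'$ is obtained from $I$ by deleting one cell. Let $P^{B,A}(I,D')$ be the probability that $I_j=I$ and $D_{j+1}=D'$, when $J\setminus I$ holds $Z$-samples, the deleted cell holds a $B$-sample, and $I'$ holds $A$-samples.

Suppose that $J\setminus I$ holds $Z$-samples and $I$ holds $U^+$-samples. By Lemma~\ref{lem:checkpoints}(2), conditioned on $D_j=D$, the assignment to $I$ is uniform in $E_D\cap(U^+)^I$. By Lemma~\ref{lem:checkpoints}(3), applying $\nxt$ to it gives $D_{j+1}$. Thus, keeping track of $I$ for the analysis, this step maps \eqref{eq:grown} exactly to
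\begin{equation}\label{eq:advanced}
\Pr[U_0,U^+]\cdot P^{U^+,U^+}(I,D').
\end{equation}

\emph{Shrink.}
We first replace \eqref{eq:advanced} by
\begin{equation}\label{eq:averaged}
\Pr[U_0,U^+]\cdot\avg_{U'}P^{U^+,U'}(I,D'),
\end{equation}
where $U'$ ranges over the $d$-dimensional spaces between $U_0$ and $U^+$. Fix $I$, $I'$, $U^+$, and the samples outside $I'$. Given $U^+$, these samples are independent of $U_0$ and $U'$. As in the first step, Lemmas~\ref{lem:checkpoints}(1) and~\ref{lem:comparison} bound the contribution of the pair $(I,I')$ by $2\lambda\varepsilon$. If $I'$ is empty, the contribution is zero. There are at most $2T$ pairs, so the replacement costs at most $4T\lambda\varepsilon$.

By Lemma~\ref{lem:checkpoints}(2), $P^{U^+,U'}(I,D')$ equals $e_{U'}(D')$ times a factor that does not depend on $U'$. The simulator chooses $U'$ with probability proportional to $e_{U'}(D')$. Hence it maps \eqref{eq:averaged} exactly to
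\[
\Pr[U_0,U',U^+]\cdot P^{U^+,U'}(I,D').
\]

Finally, forget $U^+$. Given $U_0$ and $U'$, the space $U^+$ is a random extension of $U'$ by $\lambda$ dimensions inside $Z$. It affects the last expression only through the single sample in the deleted cell. Averaged over $U^+$, that sample is uniform in $U'$ with probability $2^{-\lambda}$, and otherwise uniform in $Z\setminus U'$. A uniform element of $Z$ is the same kind of mixture, with weight at most $2^{-\lambda}$ on $U'$. So replacing the sample by a $Z$-sample costs at most $2\cdot2^{-\lambda}$ in $\ell_1$ for each pair $(I,I')$, and at most $4T2^{-\lambda}$ in all. After summing over $I$, the result is
\[
\Pr[U_0,U']\sum_I P^{Z,U'}(I,D')=\Pr[U_0,U']\cdot P_{j+1}^{U'}(D')=\nu_{j+1}(U_0,U',D').
\]
The three errors add up to the claimed bound for one stage.
\end{proof}

\subsection{One-Pass Programs with a Late Hint}\label{sec:onepass}

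The next proof follows Raz~\cite{Raz16}: it labels states by subspaces of known equations and bounds the probability of reaching each large label. We give it in full because we need both the hint and the leading constant in \eqref{eq:onepass}.

\begin{lemma}[One-Pass Bound]\label{lem:onepass}
Let $K,N,\lambda,s$ be positive integers and let $M\ge0$. Suppose that $N\le2^\lambda$ and
\begin{equation}\label{eq:onepass}
s(K-3s-3\lambda)\ge M+2\lambda.
\end{equation}
Let $\dim V=K$, let $R\subseteq V$ be a random subspace of codimension $s+\lambda$, and let $Z$ be a random hyperplane containing $R$. For a one-pass program of length $N$ and memory $M$, let $\Pi(A)$ be its last state on $A$-samples. Then
\[
\TV\bigl((\Pi(Z),R),\ (\Pi(V),R)\bigr)\le8N2^{-\lambda}.
\]
\end{lemma}

\begin{proof}
A randomized program is a mixture of deterministic ones with the same layers, so assume that the program is deterministic. For a nonzero functional $y$, let $p_t(v;y)$ be the probability of reaching state $v$ in layer $t$ on $(\ker y)$-samples. Relative to a $V$-sample, such a sample $z$ has density $2\cdot\mathbf1[y(z)=0]$. For a function $f$ on functionals and a subspace $W\subseteq V$, put
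\[
\|f\|=\E_{y\ne0}|f(y)|,\qquad \varphi_W(y)=2^{\dim W}\,\mathbf1[y\in W^\perp].
\]
Note that $\|\varphi_W\|\le1$. Set $\gamma=s+2\lambda$.

\emph{A labelled process.}
Run the program on $V$-samples, and attach to its state a label $W\subseteq V$ of dimension less than $s$. The initial label is $\{0\}$. The process may be \emph{killed}. Each step has three parts.
\begin{enumerate}
\item Read a sample $z$. If $z\in W$, kill the process. Otherwise move to the next state and replace $W$ by $W+\langle z\rangle$.
\item For each new state $v$, divide its labels into groups as follows. Let $\pi$ be the measure on labels given by the probability of being at $v$ with that label, and write $|\pi|$ for its total mass. Call a subspace $W'$ \emph{heavy} if
\[
\pi(\{W:W\supseteq W'\})\ge2^{-\gamma\dim W'}|\pi|.
\]
The zero subspace is heavy. Choose a heavy $W'$ of maximum dimension. The labels containing $W'$ form a group with \emph{core} $W'$; remove them from $\pi$. Repeat with the remaining measure until its mass is at most $2^{-\lambda}$ times the original mass. If the label of the process is in a group, replace it by the core. Otherwise kill the process.
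\item If the new label has dimension $s$, kill the process.
\end{enumerate}
Let $\mu_t(v,W)$ be the probability of being alive at $(v,W)$ after $t$ steps. Let $\theta$ be the probability of ever being killed.

\emph{The probability of being killed.}
By \eqref{eq:onepass}, $K>3s+3\lambda$. So each of the first two parts kills the process with probability at most $2^{-\lambda}$ per step.

For the third part, fix a subspace $A$ of dimension $s$. Passing to a core cannot increase $\dim(W\cap A)$. Reading $z$ increases it by at most one, and only if $z\in W+A$. Given the past, this has probability at most $2^{2s-K}$. The label can equal $A$ only after $s$ such steps, which has probability at most $(N2^{2s-K})^s$.

A group whose core has dimension $s$ removes at least a $2^{-\gamma s}$ fraction of the remaining mass. So each state has at most $\lambda2^{\gamma s}$ such groups. Taking a union bound over all these cores, the third part kills the process with total probability at most
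\[
N2^M\cdot\lambda2^{\gamma s}\cdot(N2^{2s-K})^s
\le N\lambda\,2^{M-s(K-3s-3\lambda)}
\le N2^{-\lambda}.
\]
Hence $\theta\le3N2^{-\lambda}$.

\emph{Replacing a group by its core.}
Let $W$ and $\widetilde W$ be independent labels drawn from one group, with core $W'$. By the maximality of $W'$, each $z\notin W'$ lies in $\widetilde W$ with probability at most $2^{-\gamma}$. For $y$ uniform in $W'^\perp$, the ratio $\E_W\varphi_W(y)/\varphi_{W'}(y)$ has mean $1$ and second moment
\[
\E_{W,\widetilde W}\bigl|(W\cap\widetilde W)/W'\bigr|\le1+2^{s-\gamma}=1+2^{-2\lambda}.
\]
Both $\varphi_W$ and $\varphi_{W'}$ vanish outside $W'^\perp$. By Cauchy--Schwarz, the average of $|\E_W\varphi_W-\varphi_{W'}|$ over all functionals is at most $2^{-\lambda}$. Excluding $y=0$ at most doubles this average, so
\begin{equation}\label{eq:core}
\bigl\|\E_W\varphi_W-\varphi_{W'}\bigr\|\le2\cdot2^{-\lambda}.
\end{equation}

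\emph{Approximating the likelihoods.}
Put $\widetilde p_t(v;y)=\sum_W\mu_t(v,W)\varphi_W(y)$, so that $\widetilde p_0=p_0$. Apply one step of the program on $(\ker y)$-samples to $\widetilde p_{t-1}$. The product of $\varphi_W(y)$ and the density of $z$ equals $\varphi_{W+\langle z\rangle}(y)$ if $z\notin W$, and $2\varphi_W(y)$ if $z\in W$. So the result differs from $\widetilde p_t$ only through killed mass and through the replacement of groups by cores. In the norm $\sum_v\|\cdot\|$, the first costs at most twice the mass killed in this step. By \eqref{eq:core}, the second costs at most $2\cdot2^{-\lambda}$. For each $y$ the later steps are Markov kernels and do not increase these errors. Therefore
\begin{equation}\label{eq:likelihood}
\sum_v\bigl\|p_N(v;\cdot)-\widetilde p_N(v;\cdot)\bigr\|\le2\theta+2N2^{-\lambda}.
\end{equation}

\emph{Revealing the hint.}
Given $R$, the probability that $\Pi(Z)=v$ is the average of $p_N(v;y)$ over the nonzero $y\in R^\perp$. For a label $W$, let $\alpha_W(R)$ be the corresponding average of $\varphi_W$. With probability at least $1-2^{-\lambda}$ we have $W\cap R=\{0\}$, and then
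\[
\alpha_W(R)=\frac{2^{s+\lambda}-2^{\dim W}}{2^{s+\lambda}-1}\ge1-2^{-\lambda}.
\]
Also $\alpha_W\ge0$ and $\E_R\alpha_W(R)=\|\varphi_W\|\le1$. It follows that
\[
\E_R|\alpha_W(R)-1|\le2\E_R\max\{1-\alpha_W(R),0\}\le4\cdot2^{-\lambda}.
\]
Finally, the measure $v\mapsto\sum_W\mu_N(v,W)$ is at $\ell_1$ distance $\theta$ from the law of $\Pi(V)$. Together with \eqref{eq:likelihood}, this bounds the $\ell_1$ distance between the two pairs in the lemma by
\[
(2\theta+2N2^{-\lambda})+4\cdot2^{-\lambda}+\theta\le15N2^{-\lambda}.\qedhere
\]
\end{proof}

\subsection{Memory, Samples and the Induction}\label{sec:induction}

Let $n,k,S,T$ be as in Theorem~\ref{thm:main}, and set
\[
\kappa=2k+2,\qquad
K=\Bigl\lfloor\frac n\kappa\Bigr\rfloor,\qquad
g=\Bigl\lfloor\frac K{12\kappa^2}\Bigr\rfloor,\qquad
\lambda=\Bigl\lfloor\frac g4\Bigr\rfloor,\qquad
G=48nT^2.
\]
Since $k\le n^{1/5}$ and $n$ is large, we have $K=\Theta(n/k)$ and $g,\lambda=\Theta(n/k^3)$, with absolute constants. By \eqref{eq:sigma}, $\sigma_{\kappa-1}=O(k(S+\log T+1))$. Also $n/k^4\ge n^{1/5}$, which grows faster than $\log n$. So for a sufficiently small absolute constant $c$ and all large $n$,
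\begin{equation}\label{eq:budget}
\sigma_{\kappa-1}+2\lambda\le Kg/4
\qquad\text{and}\qquad
G^{\kappa}\le2^{\lambda/2}.
\end{equation}

\begin{lemma}[Induction on the Cap]\label{lem:induction}
Put $\Delta_r=(r+1)g$. For every $0\le r\le\kappa-1$ and every $m\ge(r+1)K$,
\[
\adv_r(m,\Delta_r)\le G^r2^{-\lambda}.
\]
\end{lemma}

\begin{proof}
The case $r=0$ holds because $\adv_0=0$. Let $r\ge1$, and fix a line system with samples in a space $V$ of dimension $m\ge(r+1)K$. Use the simulator with $\Delta=\Delta_{r-1}$. Its requirement holds because $\Delta+2\lambda\le\kappa g\le K$. Every $m'>d$ satisfies $m'\ge rK$, so the induction hypothesis gives \eqref{eq:hypothesis} with $\varepsilon=G^{r-1}2^{-\lambda}$. The simulator's length satisfies $N\le2nT\le2^\lambda$.

We check \eqref{eq:onepass} for $s=\Delta_r-\lambda$ and the memory $M$ in \eqref{eq:memory}. Since $s+\lambda=\Delta_r\le\kappa g$,
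\begin{align*}
s(K-3s-3\lambda)
&\ge K(\Delta_{r-1}+g-\lambda)-3\kappa^2g^2\\
&=K(\Delta_{r-1}+\lambda)+K(g-2\lambda)-3\kappa^2g^2\\
&\ge K(\Delta_{r-1}+\lambda)+Kg/4\\
&\ge M+2\lambda.
\end{align*}
The third line uses $2\lambda\le g/2$ and $3\kappa^2g\le K/4$. The last uses \eqref{eq:budget}.

Draw a random chain $U_0\subseteq R\subseteq Z\subset V$ with codimensions $K$, $\Delta_r$, and $1$. Let $\widetilde\rho(Z)$ and $\widetilde\rho(V)$ be the outputs of $\Sim_r(U_0)$ on $Z$-samples and on $V$-samples. We compare the four pairs
\[
(\rho_r(Z),R),\qquad(\widetilde\rho(Z),R),\qquad(\widetilde\rho(V),R),\qquad(\rho_r(V),R).
\]
Given $Z$, the space $U_0$ is a random subspace of $Z$. Given $U_0$ and $Z$, the hint $R$ is independent of $\rho_r(Z)$ and of $\widetilde\rho(Z)$. So Lemma~\ref{lem:simulation} bounds the distance between the first two pairs. The same argument with $V$ in place of $Z$ bounds the distance between the last two.

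For the middle two pairs, condition on $U_0$. In the $K$-dimensional space $V/U_0$, the space $R/U_0$ is random of codimension $s+\lambda$, and $Z/U_0$ is a random hyperplane containing it. So Lemma~\ref{lem:onepass} applies. Altogether,
\begin{align*}
\adv_r(m,\Delta_r)
&\le6T^2\lambda\varepsilon+(4T^2+10N)2^{-\lambda}\\
&\le24nT^2(\varepsilon+2^{-\lambda})
\le G^r2^{-\lambda}.\qedhere
\end{align*}
\end{proof}

It remains to pass from random hyperplanes to parity samples.

\begin{proof}[Proof of Theorem~\ref{thm:main}]
By averaging, assume that the learner is deterministic. Let $\delta=2^{-\lambda/2}$. Lemma~\ref{lem:induction} and \eqref{eq:budget} give
\begin{equation}\label{eq:final}
\adv_{2k+1}(m,\kappa g)\le\delta\qquad\text{for }m\in\{n,n+1\}.
\end{equation}
By Lemma~\ref{lem:initial}, the learner's output is a function of the $(2k+1)$-capped report of a line system.

Let $V=\F_2^{n+1}$ and $Z=\ker y$, where $y$ is a uniform nonzero functional. With some probability $w\ge1/2$, the functional has the form $(x,1)$. In that case $x$ is uniform and the tape is a parity tape. Otherwise $y=(x,0)$, where $x$ is uniform and nonzero. In that case the first $n$ coordinates of each sample are uniform in a random hyperplane of $\F_2^n$, and the last coordinate is an independent uniform bit. Let $\mathcal P_1$ and $\mathcal P_0$ be the output distributions in these two cases, and let $\mathcal N$ be the output distribution on a uniform tape.

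Applying \eqref{eq:final} with $m=n+1$ gives $\TV(w\mathcal P_1+(1-w)\mathcal P_0,\mathcal N)\le\delta$. Fixing the last coordinates of the samples and applying it with $m=n$ gives $\TV(\mathcal P_0,\mathcal N)\le\delta$. Hence
\[
\TV(\mathcal P_1,\mathcal N)\le\frac{\delta+(1-w)\delta}{w}\le3\delta.
\]

Now suppose that the learner's output $\widehat x$ equals $x$ with probability $p$ on a parity tape. Let $R\subseteq Z$ be the hint, of codimension $\kappa g\le n/4$, and consider the event $(\widehat x,1)\in R^\perp$. On $Z$-samples it has probability at least $wp\ge p/2$, because $y\in R^\perp$. On $V$-samples the output is independent of $R$, so the event has probability at most $2^{\kappa g-n-1}$. By \eqref{eq:final}, $p\le2\delta+2^{-3n/4}$.

Since $\lambda=\Theta(n/k^3)$, both bounds are at most $2^{-cn/k^3}$ after decreasing $c$ if necessary.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:encryption}]
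Fix a message $b$. Modify the adversary so that it adds $b_i$ to the last bit of cell $i$ at the start of its first visit, and marks the cell as visited. This needs no extra memory or visits. It turns a parity tape into an encryption of $b$ and leaves a uniform tape uniform. By Theorem~\ref{thm:main}, the adversary's output on an encryption of $b$ is within $2^{-cn/k^3}$ of its output on a uniform tape. Apply this to both messages.
\end{proof}

\section*{Statement of AI use}

The choice of problem, the proofs, and the text of this paper were produced by an AI system (Claude).

\end{document}
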